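\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\best}{best}
\DeclareMathOperator{\gen}{gen}
\newcommand{\const}[1]{C_{\mathrm{#1}}}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\bs}{\boldsymbol}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
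\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathcal U}
\newcommand{\WW}{\mathcal W}
\newcommand{\II}{\mathcal I}
\newcommand{\FF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\RT}{\mathcal{RT}}
\newcommand{\oma}{\omega_\ell(a)}

\title[$p$-robust contraction and instance optimality]{On $\MakeLowercase{p}$-robust contraction and instance optimality of\\ adaptive FEM driven by equilibrated-flux estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $h$-adaptive finite elements of degree $p$ for the Poisson problem in two and three dimensions, steered by equilibrated-flux estimators and D\"orfler marking. Chaumont-Frelet, Dong, Gantner, and Vohral\'ik proved $p$-robust contraction and rate optimality for piecewise polynomial data, subject to an a posteriori criterion and, for optimality, to a small marking parameter. We show that their algorithm contracts $p$-robustly without this criterion. We then prove that it is instance optimal, with constants independent of $p$, for every marking parameter in $(0,1)$ and every right-hand side in $L^2$. The same optimality holds for the standard algorithm that bisects each marked element once. One ingredient is a proof of $p$-robust saturation on simplicial meshes in any dimension.
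\end{abstract}

\maketitle

\section{Introduction}

\subsection{Available results}
Adaptive finite element methods (FEM) with D\"orfler marking converge linearly~\cite{doe96,mns00} and at optimal algebraic rates~\cite{bdd04,ste07,ckns08,cfpp14}. This theory rests on the weighted residual estimator, so its constants depend on the polynomial degree $p$. Equilibrated-flux estimators are reliable and efficient with constants independent of $p$~\cite{bps09,ev15,ev20}, and one hopes for the same robustness of the algorithms they steer.

The closest result is due to Chaumont-Frelet, Dong, Gantner, and Vohral\'ik~\cite{cdgv26}, who build on~\cite{dv23} and assume a piecewise polynomial right-hand side $f$ of degree $p-1$. Their algorithm bisects each marked vertex patch until the ratio between the error indicator and a local discrete residual lifting falls below a prescribed bound, or until a maximal number of bisections is reached. In the second case, only a $p$-dependent bound $\const{lb,int}(p)$ for this ratio is known. Their contraction factor $q_{\rm ctr}$ and their optimality constant are therefore $p$-robust only if the first case always occurs. Optimality at rate $s$ also needs a small marking parameter $\theta$, and its constant contains the factor $(1-q_{\rm ctr}^{1/s})^{-s}$, which grows like $s^s$. For general $f$, and for the standard element-based algorithm, their constants depend on $p$.

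Three other lines of work are relevant. First, $p$-robust saturation under proportional increase of the degree was observed numerically in~\cite{cnsv17}. It was proved on a square in~\cite{cnsv19} and on triangular meshes by Ding and Li~\cite{dl26}. These results cover neither tetrahedra nor mesh refinement. Second, Diening and Storn~\cite{ds26} proved rate optimality for all $\theta\in(0,1)$, with the residual estimator and $p$-dependent constants. Third, the stronger property of instance optimality is known in two dimensions for a modified maximum marking~\cite{dks16,ip21}, again for fixed $p$; see also~\cite{li26}. To our knowledge, it has not been proved for D\"orfler marking, even for $p=1$.

\subsection{The present contribution}
Let $\TT_\ell$ be the adaptive meshes and $u_\ell$ the Galerkin approximations. Let $E_\ell$ be the total error, which combines the energy error and the data oscillation. We prove the following for $d\in\{2,3\}$, with all constants independent of $p$ and $f$.

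First, $\const{lb,int}(p)$ is bounded uniformly in $p$ after three bisections for $d=2$ and six for $d=3$ (Theorem~\ref{thm:deff}). These are the numbers used in~\cite{cdgv26}. Under the assumption on $f$ made there, that algorithm thus contracts the error $p$-robustly in every step, without further condition (Theorem~\ref{thm:contraction}).

Second, for every $f\in L^2(\Omega)$, the total error converges R-linearly, even if marked elements are bisected only once (Theorem~\ref{thm:linear}).

Third, and this is our main result, the vertex-based and the element-based algorithm are instance optimal for every $f\in L^2(\Omega)$ and every $\theta\in(0,1)$. That is, every conforming bisection mesh $\TT_\star$, with total error $E_\star$, satisfies
\begin{equation}\label{eq:main}
\const{card}(\#\TT_\star-\#\TT_0)\le\#\TT_\ell-\#\TT_0\quad\Longrightarrow\quad E_\ell\le\const{err}E_\star;
\end{equation}
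see Theorem~\ref{thm:instance}. Optimality at every rate $s$ follows with the constant $\const{err}\const{card}^s$.

The proof has three parts.
\begin{enumerate}[(a)]
\item We prove saturation under proportional increase of the degree in any dimension. We transfer it to mesh refinement by showing that bisection lowers the effective degree of a polynomial by a fixed factor.
\item We prove a $p$-robust form of the \emph{estimator concentration} introduced in~\cite{ds26}. Instead of the fractional Sobolev estimates used there, we use off-diagonal decay in a multilevel frame, as in adaptive wavelet methods~\cite{cdd01}.
\item We charge the marked elements to those bisections of $\TT_\star$ that the algorithm itself performs within a bounded number of steps. This is in the spirit of the analysis of orthogonal matching pursuit in~\cite{zha11}.
\end{enumerate}
The constants from our proofs are large. We do not claim that three and six bisections are minimal for contraction in every step.

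\subsection{Setting}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz polytope and $f\in L^2(\Omega)$. Let $u\in H_0^1(\Omega)$ solve $\dual{\nabla u}{\nabla v}_\Omega=\dual fv_\Omega$ for all $v\in H_0^1(\Omega)$. We write $\dual\cdot\cdot_\omega$ and $\norm\cdot\omega$ for the scalar product and norm of $L^2(\omega)$.

We refine a conforming simplicial mesh $\TT_0$ by newest-vertex bisection~\cite{mau95,ste08}. Let $\K$ be the set of all simplices that can be produced, $\gen K$ the generation of $K\in\K$, and $\T$ the set of conforming refinements of $\TT_0$. We assume that $\TT_0$ is tagged so that the closure estimate~\eqref{eq:closure} holds and the uniform meshes $\UU_k:=\{K\in\K:\gen K=dk\}$ are conforming. This is true under the matching condition of~\cite{ste08}, and for every tagging if $d=2$~\cite{kpp13}.

We write $\lesssim$ and $\simeq$ for bounds whose constants depend only on $\Omega$ and $\TT_0$. All $K\in\K$ are uniformly shape regular, with diameter $h_K\simeq2^{-\gen K/d}$. We fix $n_0\ge d$ such that intersecting elements of any mesh in $\T$ differ by at most $n_0$ generations. Two sets \emph{overlap} if their interiors intersect. We set $\beta_2:=3$ and $\beta_3:=6$.

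For $\TT_\ell\in\T$ and $p\ge1$, let $u_\ell\in\mathbb V_\ell:=\PP^p(\TT_\ell)\cap H_0^1(\Omega)$ be the Galerkin approximation, with residual $R_\ell(v):=\dual{\nabla(u-u_\ell)}{\nabla v}_\Omega$. The vertex sets of $\TT_\ell$ and of an element $T$ are $\VV_\ell$ and $\VV_T$. For $a\in\VV_\ell$, we denote by $\TT_\ell(a)$ the patch of elements containing $a$, by $\oma$ its open domain, and by $\psi^a$ the hat function. The $L^2(K)$-projection onto $\PP^n(K)$ is $\Pi_K^n$, and $\Pi_\ell^n$ is its elementwise version. The projection $Q_K^n:=\Pi_K^n-\Pi_K^{n-1}$, with $\Pi_K^{-1}:=0$, has range $\QQ^n(K)$. A local quantity evaluated on a set means its $\ell^2$-sum over that set.

\subsection{Outline}
Section~\ref{sec:estimator} establishes the required properties of the estimators. Section~\ref{sec:algorithm} derives contraction, linear convergence, and instance optimality. Appendices~\ref{app:poly} and~\ref{app:sat} contain the polynomial estimates and the proof of saturation, and Appendix~\ref{app:multi} provides the multilevel frame. The appendices use no result from Sections~\ref{sec:estimator} and~\ref{sec:algorithm}.

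\section{Equilibrated-flux estimator}\label{sec:estimator}

\subsection{Equilibrated flux}
Let $\RT^p(T):=[\PP^p(T)]^d+x\PP^p(T)$. For $a\in\VV_\ell$, consider the piecewise $\RT^p$ fields $\bs\tau\in\bs H(\div;\oma)$ whose normal trace vanishes on the faces opposite to $a$ and which satisfy $\div\bs\tau=\Pi_\ell^p(\psi^af)-\nabla\psi^a\cdot\nabla u_\ell$. Let $\bs\sigma_\ell^a$ minimize $\norm{\psi^a\nabla u_\ell+\bs\tau}{\oma}$ among them, and set $\bs\sigma_\ell:=\sum_a\bs\sigma_\ell^a$. The indicators of~\cite{cdgv26} are
\begin{align*}
\eta_\ell(T)&:=\norm{\nabla u_\ell+\bs\sigma_\ell}T+\frac{h_T}\pi\norm{(1-\Pi_\ell^p)f}T,\\
\eta_\ell(a)^2&:=\sum_{T\in\TT_\ell(a)}\Big(\norm{\psi^a\nabla u_\ell+\bs\sigma_\ell^a}T+\frac{h_T}\pi\norm{(1-\Pi_\ell^p)(\psi^af)}T\Big)^2.
\end{align*}
We use two known estimates~\cite{bps09,ev15,ev20,cv26}, both collected in~\cite[Section~2]{cdgv26}:
\begin{gather}
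\norm{\nabla(u-u_\ell)}\Omega\le\eta_\ell(\TT_\ell)\le(d+1)^{1/2}\eta_\ell(\VV_\ell),\label{eq:ps}\\
\norm{\psi^a\nabla u_\ell+\bs\sigma_\ell^a}{\oma}\lesssim\sup_{v\in H_*^1(\oma)\setminus\{0\}}\frac{R_\ell(\psi^av)-\dual{(1-\Pi_\ell^p)(\psi^af)}v_{\oma}}{\norm{\nabla v}{\oma}}.\label{eq:stab}
\end{gather}
Here $H_*^1(\oma)$ consists of the $H^1$ functions with zero mean if $a\in\Omega$, and of those vanishing on the boundary faces containing $a$ otherwise. Such functions satisfy $\psi^av\in H_0^1(\oma)$ and $\norm{\nabla(\psi^av)}{\oma}\lesssim\norm{\nabla v}{\oma}$.

\subsection{Reliability and efficiency}
We treat two variants at once:
\[
\text{(V)}\quad\II_\ell:=\VV_\ell,\ \ \bar p:=p-1;\qquad\qquad\text{(E)}\quad\II_\ell:=\TT_\ell,\ \ \bar p:=p.
\]
Let $\norm R{-1,\omega}$ be the norm of a functional $R$ on $H_0^1(\omega)$, dual to $\norm{\nabla\cdot}\omega$. We define the oscillation, the total error, and auxiliary indicators by
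\begin{gather*}
\osc(T):=h_T\norm{(1-\Pi_T^{\bar p})f}T,\qquad E_\ell^2:=\norm{\nabla(u-u_\ell)}\Omega^2+\osc(\TT_\ell)^2,\\
\mu_\ell(a)^2:=\norm{R_\ell}{-1,\oma}^2+\osc(\TT_\ell(a))^2.
\end{gather*}
If $f\in\PP^{p-1}(\TT_0)$, then $E_\ell$ is the energy error. The oscillation does not increase under refinement. Hence every refinement $\TT_k$ of $\TT_\ell$ satisfies
\begin{equation}\label{eq:pyth}
\norm{\nabla(u_k-u_\ell)}\Omega^2\le E_\ell^2-E_k^2.
\end{equation}

\begin{lemma}[$p$-robust reliability and efficiency]\label{lem:releff}
In both variants, $E_\ell\lesssim\eta_\ell(\II_\ell)$. Moreover, $\eta_\ell(a)\lesssim\mu_\ell(a)$ in variant {\rm(V)}, and $\eta_\ell(T)\lesssim\mu_\ell(\VV_T)$ in variant {\rm(E)}.
\end{lemma}

\begin{proof}
In variant (E), reliability is immediate from~\eqref{eq:ps}. In variant (V), we must also bound the oscillation. On $T\in\TT_\ell$, let $q:=Q_T^pf$ and $f^\perp:=(1-\Pi_T^p)f$. Then
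\[
f^\perp=\sum_{a\in\VV_T}(1-\Pi_T^p)(\psi^af),\qquad Q_T^{p+1}(\psi^aq)=(1-\Pi_T^p)(\psi^af)-(1-\Pi_T^p)(\psi^af^\perp).
\]
Lemma~\ref{lem:top} thus gives $\norm{q+f^\perp}T\lesssim\sum_{a\in\VV_T}\norm{(1-\Pi_T^p)(\psi^af)}T$, as required.

For efficiency, note that $(1-\Pi_T^p)(\psi^af)=(1-\Pi_T^p)(\psi^a(1-\Pi_T^{p-1})f)$. Moreover, $\norm{(1-\Pi_T^p)v}T\le h_Tp^{-1}\norm{\nabla v}T$ by~\eqref{eq:jackson}. Hence~\eqref{eq:stab} yields
\[
\norm{\psi^a\nabla u_\ell+\bs\sigma_\ell^a}{\oma}^2\lesssim\norm{R_\ell}{-1,\oma}^2+p^{-2}\sum_{T\in\TT_\ell(a)}h_T^2\norm{(1-\Pi_T^{p-1})f}T^2.
\]
This settles variant (V). In variant (E), it remains to show that $h_Tp^{-1}\norm{Q_T^pf}T\lesssim\mu_\ell(a)$ for $T\in\TT_\ell(a)$.

Let $g:=\Pi_T^pf+\Delta u_\ell\in\PP^p(T)$. The $p$-robust right inverse of the divergence~\cite{cm10,bps09} provides $\bs\tau\in\RT^p(T)$ with $\div\bs\tau=g$ and $\norm{\bs\tau}T\lesssim\norm g{-1,T}\lesssim\mu_\ell(a)$. Write $\bs\tau=x\tilde q+\bs\tau_0$ with $\tilde q\in\QQ^p(T)$ and $\bs\tau_0\in[\PP^p(T)]^d$. Then $Q_T^pf=Q_T^pg=(p+d)\tilde q$. Also, $Q_T^{p+1}(\psi^b\tilde q)=\nabla\psi^b\cdot Q_T^{p+1}\bs\tau$ for all $b\in\VV_T$. Lemma~\ref{lem:top} shows that $h_T\norm{\tilde q}T\lesssim\norm{\bs\tau}T$, which concludes the proof.
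\end{proof}

\subsection{Saturation}
Let $\cS$ be a conforming simplicial mesh. Let $\omega(\cS)$ be the interior of its union and $\FF(\cS)$ the set of faces shared by two of its elements. For data $g$ on the elements and $j$ on these faces, set
\[
R[g,j](v):=\sum_{T\in\cS}\dual gv_T+\sum_{F\in\FF(\cS)}\dual jv_F,\qquad|g,j|_\cS^2:=\sum_{T\in\cS}h_T^2\norm gT^2+\sum_{F\in\FF(\cS)}h_F\norm jF^2.
\]
Let $\norm R{N,\cS}$ be the norm of $R$ restricted to $\PP^N(\cS)\cap H_0^1(\omega(\cS))$. On a vertex patch, the trace and Friedrichs inequalities give
\begin{equation}\label{eq:upper}
\norm{R[g,j]}{-1,\oma}\lesssim|g,j|_{\TT_\ell(a)}\quad\text{for all square-integrable }g,j.
\end{equation}
The next theorem is proved in Appendix~\ref{app:sat}. It holds in every dimension $d\ge2$.

\begin{theorem}[$p$-robust saturation]\label{thm:sat}
Let $0<\epsilon\le1$, $n\in\N_0$, and $N\ge(1+\epsilon)n+d^2+1$. If $g$ and $j$ are piecewise polynomials of degree at most $n$ on $\cS$, then
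\[
\norm{R[g,j]}{-1,\omega(\cS)}+(n+1)^{-2}|g,j|_\cS\le\const{sat}\norm{R[g,j]}{N,\cS},
\]
where $\const{sat}$ depends only on $d$, $\epsilon$, and the shape regularity of $\cS$.
\end{theorem}

\begin{remark}[increase of the degree]
Let $f\in\PP^{p-1}(\TT_\ell)$. Theorem~\ref{thm:sat}, applied to $R_\ell$, shows that raising the degree from $p$ to $N\ge(1+\epsilon)p+d^2+1$ reduces the energy error at least by the factor $(1-\const{sat}^{-2})^{1/2}$. For $d=2$, a result of this type is the main theorem of~\cite{dl26}.
\end{remark}

We now replace the increase of the degree by mesh refinement. The \emph{depth} of a descendant of $T\in\TT_\ell$ is the number of generations between the two.

\begin{lemma}[saturation by bisection]\label{lem:split}
There is $\kappa\in(0,1)$, depending only on $d$, with the following property. Let $g,j$ be piecewise polynomials of degree at most $p$ on $\TT_\ell$. Let $\widehat\cS$ be a conforming mesh made of descendants of depth at least $\beta_d$. Then there are data $g'',j''$ on $\widehat\cS$ such that $j''$ vanishes outside the faces of $\TT_\ell$ and
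\begin{equation}\label{eq:small}
\sum_{T'\in\widehat\cS,\,T'\subset T}\norm{g''}{T'}^2\lesssim\kappa^p\norm gT^2,\qquad\sum_{F'\in\FF(\widehat\cS),\,F'\subset F}\norm{j''}{F'}^2\lesssim\kappa^p\norm jF^2
\end{equation}
for all $T\in\TT_\ell$ and $F\in\FF(\TT_\ell)$. Moreover, every submesh $\cS\subseteq\widehat\cS$ satisfies
\begin{equation}\label{eq:hsat}
\norm{R[g,j]}{-1,\omega(\cS)}\lesssim\norm{R[g,j]}{p,\cS}+\norm{R[g'',j'']}{-1,\omega(\cS)}.
\end{equation}
\end{lemma}

\begin{proof}
Extend $j$ by zero to the new faces, and take $\epsilon$ and $\kappa$ from Lemma~\ref{lem:reduce}. If $p<(d^2+1)/\epsilon^2$, the choice $(g'',j'')=(g,j)$ works, since $p\lesssim1$.

Otherwise, let $n:=\lfloor(1-\epsilon)p\rfloor$, so that $p\ge(1+\epsilon)n+d^2+1$. Let $g',j'$ be the $L^2$-projections of $g,j$ onto degree $n$ on the elements and faces of $\widehat\cS$. Set $g'':=g-g'$ and $j'':=j-j'$. Lemmas~\ref{lem:geometry} and~\ref{lem:reduce} give~\eqref{eq:small}. Theorem~\ref{thm:sat} gives $\norm{R[g',j']}{-1,\omega(\cS)}\lesssim\norm{R[g',j']}{p,\cS}$, and~\eqref{eq:hsat} follows from two triangle inequalities.
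\end{proof}

To apply these results, let $g_\ell:=\Pi_\ell^{\bar p}f+\Delta u_\ell$ elementwise, and let $j_\ell$ be the negative jump of the normal derivative of $u_\ell$. Then
\begin{equation}\label{eq:residual}
R_\ell=R[g_\ell,j_\ell]+R[(1-\Pi_\ell^{\bar p})f,0].
\end{equation}
Theorem~\ref{thm:sat} with $n=p$ and $\epsilon=1$, together with the Poincar\'e inequality, shows that
\begin{equation}\label{eq:inverse}
|g_\ell,j_\ell|_{\TT_\ell(a)}\lesssim p^2\mu_\ell(a),\qquad|g_\ell,j_\ell|_{\TT_\ell}\lesssim p^2E_\ell.
\end{equation}

\subsection{Discrete efficiency}
Set $\TT_\ell^{a,0}:=\TT_\ell(a)$. Obtain $\TT_\ell^{a,\beta}$ from $\TT_\ell^{a,\beta-1}$ by bisecting every element once and restoring conformity. Let $r_\ell^{a,\beta}\in\PP^p(\TT_\ell^{a,\beta})\cap H_0^1(\oma)$ be the Riesz representative of $R_\ell$ in this space, so that $\norm{\nabla r_\ell^{a,\beta}}{\oma}=\norm{R_\ell}{p,\TT_\ell^{a,\beta}}$.

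\begin{theorem}[$p$-robust discrete efficiency]\label{thm:deff}
There is $\const{lb}^*\lesssim1$ such that, for $f\in\PP^{p-1}(\TT_\ell)$,
\[
\eta_\ell(a)\le\const{lb}^*\norm{\nabla r_\ell^{a,\beta}}{\oma}\quad\text{for all }a\in\VV_\ell\text{ and }\beta\ge\beta_d.
\]
\end{theorem}

\begin{proof}
The right-hand side increases with $\beta$, so let $\beta=\beta_d$. Here $R_\ell=R[g_\ell,j_\ell]$ and $\mu_\ell(a)=\norm{R_\ell}{-1,\oma}$. Apply Lemma~\ref{lem:split} with $\cS=\widehat\cS=\TT_\ell^{a,\beta}$. By~\eqref{eq:upper}, \eqref{eq:small}, and~\eqref{eq:inverse},
\[
\mu_\ell(a)\lesssim\norm{\nabla r_\ell^{a,\beta}}{\oma}+|g'',j''|_{\TT_\ell(a)}\lesssim\norm{\nabla r_\ell^{a,\beta}}{\oma}+\kappa^{p/2}p^2\mu_\ell(a).
\]
The last term can be absorbed for $p\ge p_0$, where $p_0\lesssim1$. Lemma~\ref{lem:releff} then gives the claim.

For $p<p_0$, we use that $\beta_d$ bisections create a node inside every element and every interior face of the patch. Therefore $\eta_\ell(a)\le\const{lb,int}(p)\norm{\nabla r_\ell^{a,\beta}}{\oma}$ with a finite constant depending on $p$ and $\TT_0$; see~\cite[Proposition~5.2]{dv23} and~\cite[Sections~2.4 and~3.1]{cdgv26}. We take the maximum over these finitely many degrees.
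\end{proof}

\subsection{Estimator reduction}
Let $\TT_k\in\T$ refine $\TT_\ell$. We call $a\in\VV_k$ \emph{$m$-deep} if all elements of $\TT_k(a)$ have depth at least $m$ relative to $\TT_\ell$.

\begin{lemma}[$p$-robust estimator reduction]\label{lem:reduction}
For $m\ge\beta_d$, the set $\WW$ of $m$-deep vertices satisfies
\[
\mu_k(\WW)^2\lesssim\norm{\nabla(u_k-u_\ell)}\Omega^2+2^{-m/d}E_\ell^2.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:split} to $g_\ell,j_\ell$ and the set $\widehat\cS$ of elements of $\TT_k$ of depth at least $m$. The functional $R_k=R_\ell-\dual{\nabla(u_k-u_\ell)}{\nabla\cdot}_\Omega$ vanishes on $\mathbb V_k$. Hence $\norm{R_\ell}{p,\TT_k(a)}\le\norm{\nabla(u_k-u_\ell)}{\omega_k(a)}$. For $a\in\WW$, we use~\eqref{eq:residual}, \eqref{eq:hsat} with $\cS=\TT_k(a)$, and~\eqref{eq:upper} on the fine patch to obtain
\[
\mu_k(a)\lesssim\norm{\nabla(u_k-u_\ell)}{\omega_k(a)}+|(1-\Pi_\ell^{\bar p})f,0|_{\TT_k(a)}+|g'',j''|_{\TT_k(a)}.
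\]
The middle term also accounts for the oscillation in $\mu_k(a)$. On $\widehat\cS$, the mesh size has dropped by a factor $\lesssim2^{-m/d}$. By~\eqref{eq:small} and~\eqref{eq:inverse}, the squares of the last two terms therefore sum to at most a multiple of $2^{-m/d}(1+\kappa^pp^4)E_\ell^2$. Since $\sup_p\kappa^pp^4<\infty$, this concludes the proof.
\end{proof}

\subsection{Estimator concentration}
For $T\in\K$, define
\[
\best_T(v):=\min_{q\in\PP^p(T)}\norm{\nabla(v-q)}T,\qquad\loc(T)^2:=\best_T(u)^2+\osc(T)^2.
\]
These quantities do not refer to a mesh. Clearly,
\begin{equation}\label{eq:loc}
\loc(\TT_\ell)\le E_\ell,\qquad\sum_{T'}\loc(T')^2\le\loc(T)^2\quad\text{for non-overlapping simplices }T'\subseteq T.
\end{equation}
We use the equivalence of local and global best approximation. It is due to Veeser~\cite{vee16} and, with a $p$-independent constant, to Vohral\'ik~\cite{voh26}:
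\begin{equation}\label{eq:locglob}
\min_{v_\ell\in\mathbb V_\ell}\norm{\nabla(v-v_\ell)}\Omega^2\lesssim\sum_{T\in\TT_\ell}\best_T(v)^2\quad\text{for all }v\in H_0^1(\Omega).
\end{equation}
The next theorem says that if few elements carry most of the local errors, then few vertices carry most of the estimator.

\begin{theorem}[$p$-robust estimator concentration]\label{thm:conc}
For every $\rho>0$, there are $\delta\in(0,1)$ and $\const{con}>0$, depending only on $\rho$, $\Omega$, and $\TT_0$, with the following property. If $\TT_\ell\in\T$ and $\cS\subseteq\TT_\ell$ satisfy $\loc(\TT_\ell\setminus\cS)\le\delta E_\ell$, then there is $\WW\subseteq\VV_\ell$ with
\[
\#\WW\le\const{con}\#\cS\quad\text{and}\quad\mu_\ell(\VV_\ell\setminus\WW)\le\rho E_\ell.
\]
\end{theorem}

\begin{proof}
Let $m\ge n_0+2$ be a large integer, to be fixed at the end, and let $\delta:=m^{-1/2}$. If $\cS=\emptyset$, then~\eqref{eq:locglob} gives $E_\ell\lesssim\delta E_\ell$. For large $m$, this forces $E_\ell=0$, and we take $\WW=\emptyset$. So let $\cS\ne\emptyset$.

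\emph{Step 1 (distance from $\cS$).} Call $K,K'\in\K$ adjacent if they intersect and $|\gen K-\gen K'|\le n_0$. This defines a connected graph of bounded degree. Let $[K]$ be the element of $\TT_\ell$ that contains $K$ if there is one, and $[K]:=K$ otherwise.

If $K,K'$ are adjacent, then $[K],[K']$ are adjacent or equal. Indeed, take $x\in K\cap K'$ and elements $T,T'\in\TT_\ell$ that contain $x$ and are nested with $K$ and $K'$, respectively. Then $\gen[K]=\min\{\gen K,\gen T\}$, likewise for $K'$, and $|\gen T-\gen T'|\le n_0$.

Let $D(K)$ be the graph distance from $[K]$ to $\cS$. It differs by at most one between adjacent simplices. Passing through ancestors of the finer simplex, we see that
\begin{equation}\label{eq:D}
\begin{aligned}
D(K)&=D(T)&&\text{if }K\subseteq T\in\TT_\ell,\\
|D(K)-D(K')|&\le1+|\gen K-\gen K'|/d&&\text{if }K\cap K'\ne\emptyset.
\end{aligned}
\end{equation}

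\emph{Step 2 (splitting the error).} Let $\varphi_\nu$, $\nu=(k,z)\in\NN$, be the normalized hat functions of the uniform meshes $\UU_k$ from Appendix~\ref{app:multi}. By Lemma~\ref{lem:frame}, $e:=u-u_\ell=\sum_\nu c_\nu\varphi_\nu$ with $\norm c{\ell^2}\lesssim E_\ell$. For each $\nu=(k,z)$, fix one $U_\nu\in\UU_k(z)$ and set $D(\nu):=D(U_\nu)$. Then $|D(U)-D(\nu)|\le1$ for all $U\in\UU_k(z)$.

The $m$ shells $\{\nu:|D(\nu)-t|<m\}$ with $t\in\{2m,4m,\dots,2m^2\}$ are disjoint. We fix $t$ such that
\begin{equation}\label{eq:shell}
\sum_{|D(\nu)-t|<m}c_\nu^2\lesssim m^{-1}E_\ell^2,
\end{equation}
and set $e^-:=\sum_{D(\nu)<t}c_\nu\varphi_\nu$ and $e^+:=e-e^-$. We claim that
\begin{equation}\label{eq:cross}
|\dual{\nabla e^-}{\nabla e^+}_\Omega|\lesssim m^{-1/2}E_\ell^2.
\end{equation}
Pairs $(\nu,\nu')$ with at least one index in the shell are controlled by~\eqref{eq:shell} and~\eqref{eq:decay} with $i=0$. All other pairs have $D(\nu')-D(\nu)\ge2m$. If their supports overlap, then~\eqref{eq:D} gives $|k-k'|\ge2m-3$. By~\eqref{eq:decay}, they contribute $\lesssim2^{-m}E_\ell^2$. This proves~\eqref{eq:cross}.

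\emph{Step 3 ($e^+$ is small).} For $T\in\TT_\ell$, let $\NN_T$ be the set of all $(k,z)$ such that $T$ contains an element of $\UU_k(z)$. If $\nu\notin\NN_T$, then $\varphi_\nu$ is affine on $T$. If $\nu\in\NN_T$, then $|D(\nu)-D(T)|\le1$. Each $\nu$ lies in a bounded number of the sets $\NN_T$. There are three cases.
\begin{itemize}
\item If $D(T)\le t-2$, then $e^+$ is affine on $T$, so $\best_T(e^+)=0$.
\item If $D(T)\ge t+1$, then $e^-$ is affine on $T$. So $\best_T(e^+)=\best_T(u)$, and $T\notin\cS$.
\item Otherwise $\NN_T$ lies in the shell, and $\best_T(e^+)^2\lesssim\sum_{\nu\in\NN_T}c_\nu^2$ by~\eqref{eq:decay}.
\end{itemize}
Hence $\sum_T\best_T(e^+)^2\lesssim m^{-1}E_\ell^2$. Galerkin orthogonality and~\eqref{eq:locglob} show that $|\dual{\nabla e}{\nabla e^+}_\Omega|\lesssim m^{-1/2}E_\ell^2$. With~\eqref{eq:cross}, we obtain
\begin{equation}\label{eq:far}
\norm{\nabla e^+}\Omega^2\lesssim m^{-1/2}E_\ell^2.
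\end{equation}

\emph{Step 4 (the set $\WW$).} Let $\WW$ be the set of vertices of all $T\in\TT_\ell$ with $D(T)<t+m$. The graph has bounded degree and $t\le2m^2$, so $\#\WW\le C(m)\#\cS$.

For $a\notin\WW$, choose $v_a\in H_0^1(\oma)$ with $\norm{\nabla v_a}{\oma}\le1$ and $R_\ell(v_a)=\norm{R_\ell}{-1,\oma}$. Then
\begin{equation}\label{eq:last}
\norm{R_\ell}{-1,\oma}\le\norm{\nabla e^+}{\oma}+\sum_{D(\nu)<t}|c_\nu|\,|\dual{\nabla\varphi_\nu}{\nabla v_a}_\Omega|.
\end{equation}
Let $k(a):=\min_{T\in\TT_\ell(a)}\lfloor\gen T/d\rfloor$, so that $\oma$ has diameter $\simeq2^{-k(a)}$. Suppose that $\nu=(k,z)$ contributes to the sum. Then some $T\in\TT_\ell(a)$ overlaps some $U\in\UU_k(z)$, where $D(U)\le t$ and $D(T)\ge t+m$. By~\eqref{eq:D}, this forces $T\subset U$ and $\gen T\ge d(k+m-1)$. Thus $k(a)-k\ge m-2-n_0\ge0$.

Group the vertices $a$ by $k(a)$. Lemma~\ref{lem:scs} and Young's convolution inequality show that the sums in~\eqref{eq:last} have $\ell^2$-norm $\lesssim2^{-m/2}E_\ell$ over $a\notin\WW$. The patches of these vertices contain no element of $\cS$, so their oscillation is $\lesssim\delta E_\ell$. Together with~\eqref{eq:far}, this gives $\mu_\ell(\VV_\ell\setminus\WW)\lesssim m^{-1/4}E_\ell$. It remains to take $m$ large.
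\end{proof}

\section{Adaptive algorithm, contraction \& instance optimality}\label{sec:algorithm}

\subsection{Adaptive algorithm}

\begin{algorithm}[vertex-based (V) or element-based (E)]\label{alg}
\textbf{Input:} Mesh $\TT_0$, parameters $0<\theta\le1$ and $\const{mark}\ge1$, and, in variant {\rm(V)}, $\beta_{\max}\in\N$ and $\const{lb,max}>0$.\\
\textbf{Loop:} For $\ell=0,1,2,\dots$:
\begin{enumerate}[\rm(i)]
\item Compute $u_\ell$ and the indicators $\eta_\ell(i)$ for $i\in\II_\ell$.
\item Choose $\MM_\ell\subseteq\II_\ell$ with $\theta\,\eta_\ell(\II_\ell)\le\eta_\ell(\MM_\ell)$ and with cardinality minimal up to the factor $\const{mark}$.
\item In variant {\rm(V)}, let $\beta(a)$, for $a\in\MM_\ell$, be the smallest $\beta\ge1$ with
\[
\beta=\beta_{\max}\quad\text{or}\quad\eta_\ell(a)\le\const{lb,max}\norm{\nabla r_\ell^{a,\beta}}{\oma}.
\]
Let $\TT_{\ell+1}\in\T$ be the coarsest mesh that refines $\TT_\ell$ and all $\TT_\ell^{a,\beta(a)}$. In variant {\rm(E)}, let $\TT_{\ell+1}\in\T$ be the coarsest refinement of $\TT_\ell$ in which all marked elements are bisected.
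\end{enumerate}
\textbf{Output:} Meshes $\TT_\ell$ and approximations $u_\ell$.
\end{algorithm}

For $\const{mark}=1$, variant (V) with $\beta_{\max}\ge\beta_d$ is~\cite[Algorithm~3.1]{cdgv26}, and variant (E) is~\cite[Algorithm~B.1]{cdgv26}. Each marked index requests a bounded number of bisections. The closure estimate~\cite{bdd04,ste08,kpp13} therefore reads
\begin{equation}\label{eq:closure}
\#\TT_\ell-\#\TT_0\le\const{clos}\sum_{k=0}^{\ell-1}\#\MM_k,
\end{equation}
with $\const{clos}$ depending only on $\TT_0$ and $\beta_{\max}$.

\subsection{Error contraction}

\begin{theorem}[unconditional $p$-robust contraction]\label{thm:contraction}
Let $f\in\PP^{p-1}(\TT_0)$ and $\beta_{\max}\ge\beta_d$. With $\const{lb}:=\max\{\const{lb,max},\const{lb}^*\}$, variant {\rm(V)} satisfies
\[
\norm{\nabla(u-u_{\ell+1})}\Omega\le\Big(1-\frac{\theta^2}{(d+1)^2\const{lb}^2}\Big)^{1/2}\norm{\nabla(u-u_\ell)}\Omega\quad\text{for all }\ell\in\N_0.
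\]
\end{theorem}

\begin{proof}
Whichever test stops the local refinement, Theorem~\ref{thm:deff} ensures for marked $a$ that
\[
\eta_\ell(a)\le\const{lb}\norm{\nabla r_\ell^{a,\beta(a)}}{\oma}\le\const{lb}\norm{\nabla(u_{\ell+1}-u_\ell)}{\oma}.
\]
The last step uses $r_\ell^{a,\beta(a)}\in\mathbb V_{\ell+1}$. As in~\cite{cdgv26}, summation, marking, and~\eqref{eq:ps} give
\[
\theta^2\norm{\nabla(u-u_\ell)}\Omega^2\le(d+1)\eta_\ell(\MM_\ell)^2\le(d+1)^2\const{lb}^2\norm{\nabla(u_{\ell+1}-u_\ell)}\Omega^2.
\]
The claim follows from~\eqref{eq:pyth}.
\end{proof}

\subsection{Linear convergence}
From here on, $f\in L^2(\Omega)$ and $\beta_{\max}\ge1$ are arbitrary, and both variants are allowed.

\begin{theorem}[$p$-robust linear convergence]\label{thm:linear}
There are $N\in\N$ and $q_{\rm lin}\in(0,1)$, depending only on $\theta$, $\Omega$, and $\TT_0$, such that $E_{\ell+N}\le q_{\rm lin}E_\ell$ for all $\ell\in\N_0$.
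\end{theorem}

\begin{proof}
Let $\WW_k$ be the set of marked vertices in variant (V), and the set of vertices of marked elements in variant (E). Each $a\in\WW_k$ is a vertex of an element of $\TT_k\setminus\TT_{k+1}$. Marking and Lemma~\ref{lem:releff} give
\begin{equation}\label{eq:marked}
\theta^2E_k^2\lesssim\mu_k(\WW_k)^2.
\end{equation}
Fix $\ell$ and $m\ge\beta_d$. Call a pair $(k,a)$ with $k\ge\ell$ and $a\in\WW_k$ \emph{shallow} if $a$ is not $m$-deep relative to $\TT_\ell$.

Each $K\in\TT_\ell$ overlaps $\omega_k(a)$ for only $\lesssim2^m$ shallow pairs. To see this, note that $a\in K$ for such a pair, and choose $T\in\TT_k(a)\setminus\TT_{k+1}$. Then $T$ lies in an element of $\TT_\ell$ that touches $K$, and shallowness gives $\gen T<\gen K+m+2n_0$. There are $\lesssim2^m$ such simplices $T\in\K$. Each is bisected in at most one step $k$ and has $d+1$ vertices. This proves the count.

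For shallow pairs, we use
\[
\mu_k(a)^2\le2\norm{\nabla(u_k-u_\ell)}{\omega_k(a)}^2+2\sum_{K\in\TT_\ell\text{ overlapping }\omega_k(a)}\big(\norm{\nabla(u-u_\ell)}K^2+\osc(K)^2\big).
\]
For the other pairs, we use Lemma~\ref{lem:reduction}. Summing~\eqref{eq:marked} over $\ell\le k<\ell+N$ and using~\eqref{eq:pyth}, we find $C\lesssim1$ with
\[
N\theta^2E_{\ell+N}^2\le C\big[N(E_\ell^2-E_{\ell+N}^2)+(N2^{-m/d}+2^m)E_\ell^2\big].
\]
Choose first $m$ and then $N$ so that $C(2^{-m/d}+2^m/N)\le\theta^2/2$. The claim follows with $q_{\rm lin}^2=(C+\theta^2/2)/(C+\theta^2)$.
\end{proof}

\subsection{Optimality of D\"orfler marking}

\begin{lemma}[$p$-robust optimality of D\"orfler marking]\label{lem:marking}
Let $0<\theta<1$. There are $\delta\in(0,1)$ and $C_\theta>0$, depending only on $\theta$, $\const{mark}$, $\Omega$, and $\TT_0$, such that all $k\in\N_0$ and $\cS\subseteq\TT_k$ satisfy
\[
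\loc(\TT_k\setminus\cS)\le\delta E_k\quad\Longrightarrow\quad\#\MM_k\le C_\theta\#\cS.
\]
\end{lemma}

\begin{proof}
For $\rho>0$, take $\delta$ and $\WW$ from Theorem~\ref{thm:conc}. Let $\MM':=\WW$ in variant (V). In variant (E), let $\MM'$ be the set of elements with a vertex in $\WW$. Then $\#\MM'\lesssim\const{con}\#\cS$, and Lemma~\ref{lem:releff} gives
\[
\eta_k(\II_k\setminus\MM')\lesssim\mu_k(\VV_k\setminus\WW)\lesssim\rho\,\eta_k(\II_k).
\]
Fix $\rho$ so small that $\eta_k(\II_k\setminus\MM')^2\le(1-\theta^2)\eta_k(\II_k)^2$. Then $\MM'$ satisfies the marking criterion, so $\#\MM_k\le\const{mark}\#\MM'$.
\end{proof}

\subsection{Instance optimality}

\begin{theorem}[$p$-robust instance optimality]\label{thm:instance}
Let $0<\theta<1$. There are $\const{card}\in\N$ and $\const{err}\ge1$ such that, in both variants of Algorithm~\ref{alg}, the implication~\eqref{eq:main} holds for all $p\ge1$, $f\in L^2(\Omega)$, $\ell\in\N_0$, and $\TT_\star\in\T$. The constants depend only on $\Omega$, $\TT_0$, $\theta$, $\const{mark}$, and $\beta_{\max}$.
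\end{theorem}

\begin{proof}
Take $\delta$ and $C_\theta$ from Lemma~\ref{lem:marking}, and set $\const{err}:=2/\delta$. By Theorem~\ref{thm:linear}, there is $L\in\N$, independent of $p$ and $f$, with $E_{k+L}\le\delta E_k/2$ for all $k$.

Suppose that $E_\ell>\const{err}E_\star$. By monotonicity, $E_\star\le\delta E_k/2$ for all $k\le\ell$. Let $\mathcal B\subset\K$ be the set of simplices that are bisected in passing from $\TT_0$ to $\TT_\star$. Then $\#\mathcal B=\#\TT_\star-\#\TT_0$. Define
\[
\cS_k:=(\TT_k\setminus\TT_{k+L})\cap\mathcal B.
\]
An element of $\TT_k\setminus\cS_k$ either belongs to $\TT_{k+L}$ or is contained in an element of $\TT_\star$. Therefore~\eqref{eq:loc} yields
\[
\loc(\TT_k\setminus\cS_k)\le E_{k+L}+E_\star\le\delta E_k\quad\text{for all }k<\ell.
\]
Lemma~\ref{lem:marking} gives $\#\MM_k\le C_\theta\#\cS_k$.

A simplex lies in $\cS_k$ only if it belongs to $\TT_k$ and is bisected in one of the steps $k,\dots,k+L-1$. Hence it lies in at most $L$ of these sets. With~\eqref{eq:closure}, we conclude that
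\[
\#\TT_\ell-\#\TT_0\le\const{clos}C_\theta\sum_{k<\ell}\#\cS_k\le\const{clos}C_\theta L\,(\#\TT_\star-\#\TT_0).
\]
Choose an integer $\const{card}>\const{clos}C_\theta L$. The premise of~\eqref{eq:main} then forces $\TT_\star=\TT_0=\TT_\ell$, which contradicts $E_\ell>\const{err}E_\star$.
\end{proof}

As in~\cite{cdgv26}, but for the total error, set $\T_N:=\{\TT\in\T:\#\TT-\#\TT_0\le N\}$ and
\[
\norm u{\mathbb A_s}:=\sup_{N\in\N_0}\min_{\TT_\star\in\T_N}[p^d(N+1)]^sE_\star.
\]

\begin{corollary}[optimal convergence]
For all $0<\theta<1$ and $s>0$,
\[
\sup_{\ell\in\N_0}[p^d(\#\TT_\ell-\#\TT_0+1)]^sE_\ell\le\const{err}\const{card}^s\norm u{\mathbb A_s}.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:instance} to the best mesh in $\T_N$, where $N:=\lfloor(\#\TT_\ell-\#\TT_0)/\const{card}\rfloor$. Then use $\#\TT_\ell-\#\TT_0+1\le\const{card}(N+1)$.
\end{proof}

\begin{remark}[weighted residual estimator]
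In variant (E), the indicators enter Theorems~\ref{thm:linear} and~\ref{thm:instance} only through Lemma~\ref{lem:releff}, and the results on $\mu_\ell$ hold for both values of $\bar p$. The weighted residual estimator satisfies the same two bounds with $\bar p=p-1$ and $p$-dependent constants; see~\eqref{eq:inverse} for efficiency. Thus the classical algorithm of~\cite{ckns08} for the Poisson problem is also instance optimal for all $\theta\in(0,1)$. For $d\in\{2,3\}$, this strengthens the rate optimality proved in~\cite{ds26}.
\end{remark}

\appendix

\section{Polynomials on a simplex}\label{app:poly}
Let $K$ be a simplex of dimension $k\ge1$, with vertices $a_0,\dots,a_k$ and barycentric coordinates $\lambda_0,\dots,\lambda_k$. Derivatives are tangential to $K$, and we drop the index $K$ from the projections. Set
\[
A_K:=\sum_{i<j}\lambda_i\lambda_j(a_i-a_j)(a_i-a_j)^\top,\qquad|v|_{m,K}^2:=\int_KA_K^{\otimes m}D^mv\cdot D^mv.
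\]

\subsection{Spectral identity}
The following identity is known from the theory of Bernstein--Durrmeyer operators; cf.~\cite{bjs04}. We include its short proof.

\begin{lemma}[spectral identity]\label{lem:spectral}
For polynomials $v$ and $m\ge1$,
\[
|v|_{m,K}^2=\sum_{n\ge0}b_{n,m}\norm{Q^nv}K^2\quad\text{with}\quad b_{n,m}:=\prod_{i=0}^{m-1}(n-i)(n+k+i).
\]
\end{lemma}

\begin{proof}
Let $W=\prod_i\lambda_i^{\alpha_i}$ with $\alpha\in\N_0^{k+1}$, and let $\partial_{ij}:=(a_i-a_j)\cdot\nabla$. The field $\lambda_i\lambda_j(a_i-a_j)$ is tangential to $\partial K$, so the following integrations by parts have no boundary terms.

The orthogonal polynomials of degree $n$ for the weight $W$ are eigenfunctions of the Jacobi operator $-W^{-1}\sum_{i<j}\partial_{ij}(W\lambda_i\lambda_j\partial_{ij}\,\cdot\,)$, with eigenvalue $n(n+k+|\alpha|)$; see~\cite[Section~5.3]{dx14}. Two such polynomials $q,\tilde q$ of degrees $n,\tilde n$ therefore satisfy
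\[
\sum_{i<j}\int_KW\lambda_i\lambda_j\,\partial_{ij}q\,\partial_{ij}\tilde q=n(n+k+|\alpha|)\int_KWq\tilde q.
\]
Moreover, $\partial_{ij}q$ is orthogonal of degree $n-1$ for the weight $W\lambda_i\lambda_j$, because $\partial_{ij}(W\lambda_i\lambda_j\PP^{n-2})\subseteq W\PP^{n-1}$. We start with $W=1$ and iterate $m$ times. Each step lowers $n$ by one and raises $|\alpha|$ by two.
\end{proof}

The eigenvalues of $A_K$ are at most $h_K^2$. By density, the case $m=1$ gives
\begin{equation}\label{eq:jackson}
\sum_{n\ge0}n(n+k)\norm{Q^nv}K^2\le h_K^2\norm{\nabla v}K^2\quad\text{for all }v\in H^1(K).
\end{equation}

\subsection{Traces}
Let $F$ be the face opposite to a vertex $a$, and let $H$ be the corresponding height. For $q\in\PP^n(K)$, we have $(x-a)\cdot\nabla q-nq\in\PP^{n-1}(K)$. Integrating $\div((x-a)q^2)$ over $K$ thus gives
\begin{equation}\label{eq:iso}
H\norm qF^2=(2n+k)\norm qK^2\quad\text{for all }q\in\QQ^n(K).
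\end{equation}
For triangles, this identity is also used in~\cite{dl26}. The dimensions agree, so restriction is a bijection from $\QQ^n(K)$ onto $\PP^n(F)$.

Expanding $w\in\PP^n(K)$ in the spaces $\QQ^i(K)$ and using the Cauchy--Schwarz inequality, we obtain the classical inverse estimates (cf.~\cite{wh03})
\begin{equation}\label{eq:markov}
H\norm wF^2\le(n+1)(n+k)\norm wK^2,\qquad h_K\norm{\nabla w}K\lesssim(n+1)^2\norm wK.
\end{equation}
For the second, note that $q\in\QQ^i(K)$ satisfies $\norm{\nabla q}K^2=\dual q{\partial_{\bs n}q}_{\partial K}$. Hence $h_K\norm{\nabla q}K\lesssim i^{3/2}\norm qK$ by~\eqref{eq:iso} and the first estimate.

\begin{lemma}[square function estimate]\label{lem:square}
For all $v\in H^1(K)$,
\[
\sum_{n\ge0}(2n+k)H\norm{\Pi_F^nv-\Pi_K^nv}F^2\le4h_K^2\norm{\nabla v}K^2.
\]
\end{lemma}

\begin{proof}
Let $q\in\QQ^n(K)$ have the trace $\Pi_F^nv-\Pi_K^nv$ on $F$. Since $\div((x-a)q)\in\PP^n(K)$, the divergence theorem gives
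\begin{align*}
H\norm qF^2=H\dual q{v-\Pi_K^nv}_F&=\dual q{(x-a)\cdot\nabla(v-\Pi_K^nv)}_K\\
&=\dual q{Q^n((x-a)\cdot\nabla v)-nQ^nv}_K.
\end{align*}
With~\eqref{eq:iso}, this yields $(2n+k)H\norm qF^2\le\norm{Q^n((x-a)\cdot\nabla v)-nQ^nv}K^2$. Sum over $n$, and use Bessel's inequality and~\eqref{eq:jackson}.
\end{proof}

\begin{lemma}[top-degree component]\label{lem:top}
For $n\ge1$ and $q\in\QQ^n(K)$, we have $\norm qK\lesssim\sum_i\norm{Q^{n+1}(\lambda_iq)}K$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_i$, and write $\lambda q=w_{n-1}+w_n+w_{n+1}$ with $w_l\in\QQ^l(K)$. The product rule and the polarized form of Lemma~\ref{lem:spectral} give
\[
|\lambda q|_{1,K}^2=\int_KA_K\nabla q\cdot\nabla(\lambda^2q)+\int_Kq^2A_K\nabla\lambda\cdot\nabla\lambda\ge n(n+k)\norm{\lambda q}K^2.
\]
Expanding both sides, we obtain $(2n+k-1)\norm{w_{n-1}}K^2\le(2n+k+1)\norm{w_{n+1}}K^2$. On the face $\{\lambda=0\}$, we have $w_n=-w_{n-1}-w_{n+1}$. So~\eqref{eq:iso} gives $\norm{w_n}K\lesssim\norm{w_{n-1}}K+\norm{w_{n+1}}K$. Thus $\norm{\lambda_iq}K\lesssim\norm{Q^{n+1}(\lambda_iq)}K$, and we sum over $i$.
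\end{proof}

\subsection{Degree reduction}
We call a simplex $K'\subset K$ of the same dimension \emph{small in $K$} if
\begin{equation}\label{eq:tv}
\tfrac12\sum_i|\lambda_i(y)-\lambda_i(y')|\le\tfrac34\quad\text{for all }y,y'\in K'.
\end{equation}
If $K'$ is small in $K$, then a face of $K'$ that lies in a face $F$ of $K$ is small in $F$.

\begin{lemma}[descendants are small]\label{lem:geometry}
Every descendant of $T\in\K$ of depth at least $\beta_d$ is small in $T$.
\end{lemma}

\begin{proof}
The left-hand side of~\eqref{eq:tv} is the largest increment of a partial sum $\lambda_I=\sum_{i\in I}\lambda_i$. It suffices to bound these increments along the edges of the descendants of depth exactly $\beta_d$. Bisection commutes with affine maps, so we may work on reference simplices.

For $d=2$, take the triangle with vertices $(0,0),(1,0),(1,1)$, which is first bisected along its hypotenuse. The nonzero gradients $\nabla\lambda_I$ are $\pm(1,0)$, $\pm(0,1)$, and $\pm(1,-1)$. After three bisections, the edge vectors are $(\pm\frac12,0)$, $(0,\pm\frac12)$, and $(\pm\frac14,\pm\frac14)$. So the increments are at most $\frac12$.

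For $d=3$, the three tags of~\cite{mau95} are represented by $a_0=0$, $a_1=(1,0,0)$, and
\[
\begin{array}{c|cc|l}
\text{tag}&a_2&a_3&\lambda_0,\ \lambda_1,\ \lambda_2,\ \lambda_3\\\hline
3&(1,1,0)&(1,1,1)&1-x_1,\ \ x_1-x_2,\ \ x_2-x_3,\ \ x_3\\
2&(1,1,0)&(\frac12,\frac12,\frac12)&1-x_1-x_3,\ \ x_1-x_2,\ \ x_2-x_3,\ \ 2x_3\\
1&(\frac12,\frac12,0)&(\frac12,\frac12,\frac12)&1-x_1-x_2,\ \ x_1-x_2,\ \ 2x_2-2x_3,\ \ 2x_3.
\end{array}
\]
Up to translations and signed permutations of the coordinates, the children of each row are copies of the next row. The children of the last row are copies of the first, scaled by $\frac12$. Descendants of depth six are thus copies of their ancestor, scaled by $\frac14$. It therefore suffices to check that $|\nabla\lambda_I\cdot t|\le3$ for all signed permutations $t$ of edge vectors.

For tag~3, all entries of both vectors lie in $\{0,\pm1\}$. For the other tags, we list the vectors up to signed permutations. For tag~2, the nonzero gradients are $(1,1,0)$, $(2,0,0)$, $(2,1,1)$, and the edges are $(1,0,0)$, $(1,1,0)$, $(\frac12,\frac12,\frac12)$. The largest product is $3$. For tag~1, the gradient $(2,2,0)$ occurs in addition, and the edges are $(1,0,0)$, $(\frac12,0,0)$, $(\frac12,\frac12,0)$, $(\frac12,\frac12,\frac12)$. The largest product is $2$.
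\end{proof}

\begin{lemma}[degree reduction]\label{lem:reduce}
There are $\epsilon\in(0,\frac14)$ and $\kappa\in(0,1)$, depending only on $d$, with the following property. Let $k\le d$, $p\ge1/\epsilon$, and $n:=\lfloor(1-\epsilon)p\rfloor$. For every family of non-overlapping simplices $K'$ that are small in $K$,
\[
\sum_{K'}\norm{(1-\Pi_{K'}^n)w}{K'}^2\le2\kappa^p\norm wK^2\quad\text{for all }w\in\PP^p(K).
\]
\end{lemma}

\begin{proof}
Let $\gamma:=1-\frac1{16(d+1)}$ and $y,y'\in K'$. By~\eqref{eq:tv}, $\sum_i\min\{\lambda_i(y),\lambda_i(y')\}\ge\frac14$. Hence $\sum_{i\ne j}\lambda_i(y)\lambda_j(y')\le\gamma$. Since $y-y'=\sum_{i\ne j}\lambda_i(y)\lambda_j(y')(a_i-a_j)$, the Cauchy--Schwarz inequality gives
\[
(\xi\cdot(y-y'))^2\le\gamma\sum_{i,j}\lambda_i(y)\lambda_j(y')(\xi\cdot(a_i-a_j))^2\quad\text{for all vectors }\xi.
\]
Let $y,y'$ run over the vertices of $K'$. Multiply by the corresponding barycentric coordinates of a point $x\in K'$, and sum. The $\lambda_i$ are affine, so this yields $A_{K'}(x)\le\gamma A_K(x)$. Consequently, $\sum_{K'}|w|_{m,K'}^2\le\gamma^m|w|_{m,K}^2$ for all $m$.

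Choose $\epsilon$ with $(1-2\epsilon)^{-2}\le\gamma^{-1/2}$, and let $m:=\lfloor\epsilon p\rfloor$. The numbers $b_{n,m}$ are nondecreasing in $n$. Lemma~\ref{lem:spectral}, applied on each $K'$ and on $K$, gives
\[
\sum_{K'}\norm{(1-\Pi_{K'}^n)w}{K'}^2\le\gamma^m\frac{b_{p,m}}{b_{n+1,m}}\norm wK^2\le\gamma^m(1-2\epsilon)^{-2m}\norm wK^2\le\gamma^{m/2}\norm wK^2.
\]
The claim follows with $\kappa:=\gamma^{\epsilon/2}$.
\end{proof}

\section{Proof of saturation}\label{app:sat}
We prove Theorem~\ref{thm:sat}. In this appendix, hidden constants depend only on $d$, $\epsilon$, and the shape regularity of $\cS$. We write $R:=R[g,j]$ and $\omega:=\omega(\cS)$, and we denote the local mesh size by $h$. The norm $\norm\cdot\FF$ is the $L^2$-norm over $\FF(\cS)$. Set
\[
P:=n+1,\qquad M:=2+\lfloor\epsilon n/(d^2+1)\rfloor.
\]
Then $M-1\simeq P$ and $n+(d^2+1)(M-1)\le N$. All piecewise polynomials below have degree at most $n+(d^2+1)(M-1)\lesssim P$.

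For a subsimplex $G$ of the mesh, define
\[
\norm w{*,G}^2:=P^{-2(d-\dim G)}|G|^{-1}\norm wG^2,
\]
with the counting measure on vertices. Iterating~\eqref{eq:markov} gives, for such polynomials,
\begin{equation}\label{eq:startrace}
\norm w{*,G}\lesssim\norm w{*,K}\quad\text{if }G\subseteq K.
\end{equation}

\subsection{Boundary layers}
The Fej\'er kernel defines a polynomial $\Phi$ of degree $M-1$ by
\[
\Phi(\sin^2\vartheta):=\frac{\sin^2(M\vartheta)}{M^2\sin^2\vartheta}=1-\frac2{M^2}\sum_{i,l=1}^M\sin^2((i-l)\vartheta).
\]
It satisfies $\Phi(0)=1$ and, for $0<t\le1$,
\begin{equation}\label{eq:fejer}
0\le\Phi(t)\le\min\{1,(M^2t)^{-1}\},\qquad1-\Phi(t)\gtrsim\min\{1,M^2t\}.
\end{equation}
The last bound follows from the second formula if $M\vartheta\le\pi/2$. For $\pi/(2M)\le\vartheta\le\pi/2$, we have $M^2t\ge2$ and hence $\Phi(t)\le\frac12$.

\emph{Cutoff.} On an element or face $K$, let $\chi_K:=\prod_i(1-\Phi(\lambda_i))$. It vanishes on $\partial K$ and takes values in $[0,1]$. We claim that
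\begin{equation}\label{eq:cutoff}
\dual{\chi_Kw}w_K\gtrsim\norm wK^2\quad\text{for all }w\in\PP^n(K).
\end{equation}
Apply the trace estimate~\eqref{eq:markov} on the simplices $\{\lambda_i\ge t\}$ with $t\le\frac12$, and integrate over $t$. This shows that the layer $\{\lambda_i<cP^{-2}\}$ carries $\lesssim c\norm wK^2$ of the integral of $w^2$. For a small fixed $c$, half of the integral therefore lies outside all these layers. There, $\chi_K\gtrsim1$ by~\eqref{eq:fejer}.

\emph{Extension.} Let $G$ be a subsimplex. Let $w\in\PP^l(G)$, $l\ge1$, vanish on all proper subsimplices of $G$. Write $w$ as a homogeneous polynomial $\tilde w$ of degree $l$ in the barycentric coordinates of $G$. Then $\tilde w$ is divisible by each of these coordinates. With $s:=\sum_{a\in\VV_G}\psi^a$, define
\[
X_Gw:=\Phi(1-s)^d\,\tilde w\big((\psi^a)_{a\in\VV_G}\big).
\]
This is a continuous piecewise polynomial of degree at most $l+d(M-1)$. It equals $w$ on $G$ and vanishes on every subsimplex that does not contain $G$.

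Let $T\supsetneq G$ be an element, and let $c:=d-\dim G$. Write the points of $T$ as $sy+(1-s)y'$, with $y\in G$ and $y'$ in the opposite subsimplex. The Jacobian is proportional to $s^{\dim G}(1-s)^{c-1}$, and $X_Gw=\Phi(1-s)^ds^lw(y)$. By~\eqref{eq:fejer}, $\int_0^1\Phi(t)^{2d}t^{c-1}\,dt\lesssim M^{-2c}$. Hence
\begin{equation}\label{eq:ext}
\norm{X_Gw}{*,T}\lesssim\norm w{*,G}.
\end{equation}

\subsection{Discrete inverse estimate}
We show that
\begin{equation}\label{eq:dinv}
P^{-2}\norm{hg}\omega+P^{-1}\norm{h^{1/2}j}\FF\lesssim\norm R{N,\cS}.
\end{equation}
First test with $v|_T:=h_T^2\chi_Tg$. By~\eqref{eq:cutoff} and~\eqref{eq:markov},
\[
\norm{hg}\omega^2\lesssim R(v)\lesssim\norm R{N,\cS}P^2\norm{hg}\omega.
\]
Next test with $v:=\sum_{F\in\FF(\cS)}h_FX_F(\chi_Fj)$, whose degree is at most $n+2d(M-1)\le N$. By~\eqref{eq:ext} and~\eqref{eq:markov}, $\norm{h^{-1}v}\omega\lesssim P^{-1}\norm{h^{1/2}j}\FF$ and $\norm{\nabla v}\omega\lesssim P\norm{h^{1/2}j}\FF$. Therefore
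\[
\norm{h^{1/2}j}\FF^2\lesssim R(v)-\dual gv_\omega\lesssim\big(P\norm R{N,\cS}+P^{-1}\norm{hg}\omega\big)\norm{h^{1/2}j}\FF.
\]
This proves~\eqref{eq:dinv}, and with it the bound for $|g,j|_\cS$ in Theorem~\ref{thm:sat}.

\subsection{Conforming averaging}
Let $w=(w_T)_{T\in\cS}$ be a discontinuous piecewise polynomial of degree $l$, where $1\le l\le n+M-1$. Let $[w]$ denote its jump on interior faces and its trace on boundary faces, that is, on faces of only one element. We construct $\widetilde w\in\PP^N(\cS)\cap H_0^1(\omega)$ with
\begin{equation}\label{eq:avg}
\norm{h^{-1}(\widetilde w-w)}\omega^2\lesssim P^{-2}\sum_Fh_F^{-1}\norm{[w]}F^2,
\end{equation}
where the sum runs over all faces. See~\cite{be07} for an estimate of this type on tensor-product meshes.

Call $G$ a boundary subsimplex if it lies in a boundary face. Set $w^0:=w$. Suppose that $w^i$ is single-valued on all subsimplices of dimension less than $i$, and zero on the boundary ones among them. For each subsimplex $G$ of dimension $i$, let $w_G:=0$ if $G$ is a boundary subsimplex. Otherwise, let $w_G:=w^i_{T_G}|_G$ for some fixed element $T_G\supset G$. Then $w_G-w_T^i|_G$ vanishes on the proper subsimplices of $G$ for every element $T\supset G$. So we may set
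\[
w_T^{i+1}:=w_T^i+\sum_{G\subset T,\ \dim G=i}X_G(w_G-w_T^i|_G)\big|_T.
\]
The function $w^{i+1}$ satisfies the induction hypothesis for $i+1$. Thus $\widetilde w:=w^d$ is conforming, of degree at most $l+d^2(M-1)\le N$.

Each element $T\supset G$ is linked to $T_G$, or to a boundary face containing $G$, by a chain of elements that meet in faces containing $G$. Indeed, a chain component without such a boundary face covers a neighborhood of the barycenter of $G$, and thus contains all elements around $G$. The chains have bounded length. By~\eqref{eq:ext} and~\eqref{eq:startrace},
\[
\norm{w^{i+1}-w^i}{*,T}\lesssim\sum_F\norm{[w^i]}{*,F},
\]
where the sum runs over the faces in the chains starting at $T$. By~\eqref{eq:startrace} again,
\[
\norm{[w^{i+1}]}{*,F}\lesssim\norm{[w^i]}{*,F}+\sum_{T\supset F}\norm{w^{i+1}-w^i}{*,T}.
\]
We square these estimates, weight them with $h^{d-2}$, and sum. The mesh size is comparable along chains, so induction over $i$ gives~\eqref{eq:avg}.

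\subsection{Choice of the degree}
Let $v\in H_0^1(\omega)$ with $\norm{\nabla v}\omega=1$, and set
\[
J_l^2:=\sum_{T\in\cS}\sum_{F\subset T}h_T^{-1}\norm{\Pi_F^lv-\Pi_T^lv}F^2.
\]
Lemma~\ref{lem:square} gives $\sum_l(l+1)J_l^2\lesssim1$. Among the $M-1\simeq P$ degrees $l\in\{n+1,\dots,n+M-1\}$, there is therefore one with
\[
J_l\lesssim P^{-1}.
\]
(In~\cite{dl26}, one-dimensional Legendre projections are averaged over a window of degrees for a similar purpose.)

Let $w_T:=\Pi_T^lv$. Integration by parts gives
\[
\dual{\nabla(v-w_T)}{\nabla w_T}_T=\sum_{F\subset T}\dual{\Pi_F^lv-w_T}{\partial_{\bs n}w_T}_F.
\]
With~\eqref{eq:markov}, we obtain $\sum_T\norm{\nabla w_T}T^2\lesssim1+P^2J_l^2\lesssim1$.

The projection $\Pi_F^lv$ is single-valued and vanishes on boundary faces. Hence $\sum_Fh_F^{-1}\norm{[w]}F^2\lesssim J_l^2$. By~\eqref{eq:avg} and~\eqref{eq:markov}, the conforming function $\widetilde w$ satisfies
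\[
\norm{h^{-1}(w-\widetilde w)}\omega\lesssim P^{-2},\qquad\sum_{F\in\FF(\cS)}h_F^{-1}\norm{\Pi_F^lv-\widetilde w}F^2\lesssim P^{-2},\qquad\norm{\nabla\widetilde w}\omega\lesssim1.
\]
The data $g,j$ have degree at most $n<l$. So~\eqref{eq:dinv} finally yields
\begin{align*}
R(v)&=R(\widetilde w)+\dual g{w-\widetilde w}_\omega+\sum_{F\in\FF(\cS)}\dual j{\Pi_F^lv-\widetilde w}_F\\
&\lesssim\norm R{N,\cS}+P^{-2}\norm{hg}\omega+P^{-1}\norm{h^{1/2}j}\FF\lesssim\norm R{N,\cS}.
\end{align*}
This concludes the proof of Theorem~\ref{thm:sat}.\qed

\section{Multilevel frame}\label{app:multi}
Let $\NN$ be the set of pairs $\nu=(k,z)$, where $k\in\N_0$ and $z$ is an interior vertex of $\UU_k$. Let $\varphi_\nu$ be the corresponding hat function, scaled so that $\norm{\nabla\varphi_\nu}\Omega=1$. The two lemmas below are standard in multilevel theory~\cite{osw94}. We prove them in the form needed above.

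\begin{lemma}[strengthened Cauchy--Schwarz inequality]\label{lem:scs}
Let $k\le k'$. Let $\omega_i\subseteq\Omega$ be open sets of diameter $\lesssim2^{-k'}$ with bounded overlap, and let $v_i\in H_0^1(\omega_i)$ with $\norm{\nabla v_i}\Omega\le1$. Then the matrix $\big(|\dual{\nabla\varphi_{k,z}}{\nabla v_i}_\Omega|\big)_{z,i}$ has spectral norm $\lesssim2^{-(k'-k)/2}$.
\end{lemma}

\begin{proof}
An entry vanishes unless $\omega_i$ meets a face of $\UU_k$, since otherwise $\varphi_{k,z}$ is harmonic in $\omega_i$. The remaining sets $\omega_i$ lie within distance $\lesssim2^{-k'}$ of these faces. This strip occupies a fraction $\lesssim2^{k-k'}$ of the support of $\varphi_{k,z}$. So the squares of the entries in each row sum to $\lesssim2^{k-k'}$. Each column has a bounded number of nonzero entries, and the claim follows.
\end{proof}

Apply the lemma with the hat functions of level $k'$ as the $v_i$. Young's convolution inequality then gives, for $c,c'\in\ell^2(\NN)$ and $i\ge0$,
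\begin{equation}\label{eq:decay}
\sum_{\nu,\nu':\,|k-k'|\ge i}|c_\nu|\,|c'_{\nu'}|\,|\dual{\nabla\varphi_\nu}{\nabla\varphi_{\nu'}}_\Omega|\lesssim2^{-i/2}\norm c{\ell^2}\norm{c'}{\ell^2}.
\end{equation}
In particular, $\sum_\nu c_\nu\varphi_\nu$ converges unconditionally in $H_0^1(\Omega)$, and its norm is $\lesssim\norm c{\ell^2}$.

\begin{lemma}[stable decomposition]\label{lem:frame}
Every $v\in H_0^1(\Omega)$ has an expansion $v=\sum_\nu c_\nu\varphi_\nu$ with $\norm c{\ell^2}\lesssim\norm{\nabla v}\Omega$.
\end{lemma}

\begin{proof}
Extend $v$ by zero. Define $I_kv\in\PP^1(\UU_k)\cap H_0^1(\Omega)$ by taking, at each interior vertex $z$, the mean of $v$ over the ball $B(z,2^{-k})$. For $U\in\UU_k$, let $B_U$ be a ball of radius $\simeq2^{-k}$ that contains $U$ and the balls around its vertices.

For every affine $q$, we have $\norm{v-I_kv}U\lesssim\norm{v-q}{B_U}$. At interior vertices, this uses that the means reproduce $q$. At boundary vertices, it uses that $B_U\setminus\Omega$ contains a ball of radius $\gtrsim2^{-k}$, on which $q=q-v$.

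Split $v$ at the frequency $|\xi|=2^k$, and apply the Bramble--Hilbert lemma to the low-frequency part. This gives
\[
\sum_k4^k\norm{v-I_kv}\Omega^2\lesssim\int_{\R^d}\sum_k4^k\min\{1,4^{-k}|\xi|^2\}^2|\widehat v(\xi)|^2\,d\xi\lesssim\norm{\nabla v}\Omega^2.
\]
With $I_{-1}:=0$, write $(I_k-I_{k-1})v=\sum_zc_{k,z}\varphi_{k,z}$. Then $\sum_zc_{k,z}^2\simeq4^k\norm{(I_k-I_{k-1})v}\Omega^2$. Summation over $k$, with the Friedrichs inequality for $k=0$, concludes the proof.
\end{proof}

\end{document}
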